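\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Pj}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\fm}{\mathfrak m}
\newcommand{\OO}{\mathcal O}
\newcommand{\Db}{\mathrm D^{\mathrm b}}
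\newcommand{\gr}{\mathrm{gr}}
\newcommand{\num}{\mathrm{num}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\Ku}{Ku}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}

\title{Gepner stability conditions via elementary modifications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Aravena, Liu, and Tevelev proved that the graded matrix factorizations
of a smooth complex hypersurface carry a numerical Bridgeland stability
condition of Gepner type, with a mass--Hom bound and with support on
the full numerical Grothendieck group. We give a short proof by
induction on the number of variables, based on Langton's elementary
modifications. The construction applies to every weighted homogeneous
polynomial. Its central charge is the supertrace, as conjectured by Toda.
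\end{abstract}

\maketitle

\section{Introduction}

Consider a form $W$ of degree $d\ge2$ in $N$ variables whose zero
locus $X\subset\Pj^{N-1}$ is smooth. If $N>d$, then $X$ is Fano, and its
\emph{Kuznetsov component} is defined by the decomposition
\[
 \Db(X)=\langle\Ku(X),\OO_X,\ldots,\OO_X(N-d-1)\rangle.
\]
If $N=d$, then $X$ is Calabi--Yau. Orlov~\cite[Theorem~3.11]{Orlov}
showed that the category $\MF^{\gr}(W)$ of graded matrix factorizations
is equivalent to $\Ku(X)$ in the first case and to $\Db(X)$ in the second.
The grading shift $\tau E=E(1)$ of this category satisfies
$\tau^d\simeq[2]$. Toda conjectured that there is a stability condition
on which $\tau$ acts as a rotation.

\begin{definition}[{\cite[Definition~1.1]{TodaMF}}]
Let $\Phi$ be an exact autoequivalence and $s$ a real number.
A stability condition $(Z,\cP)$ is \emph{of Gepner type $(\Phi,s)$} if
$Z\circ\Phi=e^{i\pi s}Z$ and $\Phi\cP(\phi)=\cP(\phi+s)$ for all $\phi\in\R$.
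\end{definition}

Our purpose is to give a simpler proof of the following result.

\begin{theorem}[{Aravena--Liu--Tevelev \cite[Theorem~1.2]{ALT}}]\label{thm:main}
Suppose that $X=\{W=0\}\subset\Pj^{N-1}$ is a smooth complex
hypersurface of degree $d$, where $N\ge d\ge2$. There is a numerical
stability condition $\sigma$ of Gepner type $(\tau,2/d)$ on
$\MF^{\gr}(W)$, and hence on $\Ku(X)$ if $N>d$ and on $\Db(X)$ if $N=d$.
It has the support property on the full group
$K_{\num}(\MF^{\gr}(W))$. Each object $A$ admits a constant $C_A>0$ with
\begin{equation}\label{eq:mass-hom}
 \sum_{n\in\Z}\dim_\C\Hom(A,E[n])\le C_A\,m_\sigma(E)
 \qquad\text{for all }E,
\end{equation}
where $m_\sigma$ denotes the mass.
\end{theorem}

Theorem~\ref{thm:all-weights} below allows any number of variables
and any positive weights. For isolated singularities it is Toda's
conjecture~\cite[Conjecture~1.2]{TodaMF}. Its existence part needs no
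assumption on the singularities of $W$.

Several cases were known before~\cite{ALT}.
Takahashi~\cite{Takahashi} and Kajiura--Saito--Takahashi~\cite{KST}
treated simple singularities. On the Fano side,
Toda~\cite{TodaOK} treated cubic surfaces, cubic threefolds, and
general cubic fourfolds containing a plane, and Liu~\cite{Liu} treated
cubic fivefolds. Wu~\cite{Wu} used products of elliptic curves to handle
degrees $3$, $4$, and $6$ in dimension at least three.
On the Calabi--Yau side, elliptic curves and quartic surfaces appear
in~\cite{TodaMF}. A manuscript released by OpenAI~\cite{OAI} treats
quintic threefolds by means of a strong Bogomolov--Gieseker inequality.

The proof in~\cite{ALT} builds stability conditions on tensor products
with type~$A$ quiver categories, one factor at a time, using reflection
functors. The Thom--Sebastiani theorem and an equivariant category
then give the Fermat case. A Waring decomposition presents $X$ as a
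linear section of a Fermat hypersurface, and stability is restricted to
this section through Ind-completions, as also in~\cite{Wu}.

We use none of these constructions. Instead of restricting stability
conditions to a hyperplane, we lift them from a hyperplane, starting
with the polynomial $0$ in no variables. Let
\[
 F:\MF^{\gr}(W)\longrightarrow\MF^{\gr}(W|_{z=0})
\]
set one variable $z$ equal to zero. One cannot expect $F$ to preserve
semistability. For example, it sends the factorization
$z^k\cdot z^{d-k}$ of $z^d$, with $0<k<d$, to a sum of two objects whose phases
differ by $|1-2k/d|$. This difference is, however, at most $1-2/d$.
In general, we look for semistable objects $E$ for which the
phases of $FE$ lie in an interval of length $1-2/d$. Since this length
is less than $1$, the charges of the factors of $FE$ cannot cancel.

The inductive step has three parts. First, elementary modifications
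along $z=0$ cut any object at any phase $\theta$, up to an error of
$\frac12-\frac1d$ (Proposition~\ref{prop:cuts}). Next, among these
approximate truncations we maximize a linear function of the charge.
For generic $\theta$ the maximizers are the truncations of a
t-structure (Corollary~\ref{cor:aisles}). Finally, these t-structures
are nested and define a slicing. The Gepner symmetry is immediate,
because every definition is compatible with~$\tau$.
Orlov's theorem and Riemann--Roch enter only at the end, to identify
the category and to show that its numerical group has finite rank.

The argument draws on several earlier ideas. Repeated elementary
modification is Langton's method of semistable reduction~\cite{Langton};
see \cite{AP} and \cite[Section~16]{Families} for versions with complexes.
When the error is zero, our construction is of the kind studied by
Polishchuk~\cite{Polishchuk} and Macr\`i--Mehrotra--Stellari~\cite{MMS}.
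The use of phase intervals of length less than $1$ goes back to
Bridgeland's deformation theorem~\cite[Section~7]{Bridgeland}.
The plan of constructing nested aisles with a mass estimate, and only
then semistable objects, comes from \cite[Section~4]{OAI} and
\cite[Section~3]{ALT}. The latter also finds a torsion pair by an
extremal choice. No result of these two papers is used below, and we do
not compare our stability conditions with theirs.

\section{Generalities on categories}

\subsection{Stability conditions}

By a \emph{triangle} $A\to B\to C$ we mean the first two maps of a
distinguished triangle. We then call $B$ an \emph{extension} of $A$ and
$C$, and $A$ the \emph{fiber} of $B\to C$. We use the octahedral axiom
without comment in the following form: the fiber of a composition of two
maps is an extension of their fibers, and likewise for cones.

A \emph{slicing} $\cP$ consists of full additive subcategories
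$\cP(\phi)$, $\phi\in\R$, subject to three
axioms~\cite[Definition~3.3]{Bridgeland}. One has
$\cP(\phi+1)=\cP(\phi)[1]$; one has $\Hom(\cP(\phi),\cP(\psi))=0$
for $\phi>\psi$; and each nonzero object has a finite Harder--Narasimhan
(HN) filtration with factors in $\cP(\phi_1),\ldots,\cP(\phi_r)$,
where $\phi_1>\cdots>\phi_r$. Together with a homomorphism $Z:K_0\to\C$,
it is a \emph{stability condition} if $Z(M)\in\R_{>0}e^{i\pi\phi}$
whenever $0\ne M\in\cP(\phi)$. Such objects $M$ are called \emph{semistable}.
The \emph{mass} $m(M)$ of any object is the sum of $|Z|$ over its HN factors.

For an interval $I$, the category $\cP(I)$ of objects with all HN phases
in $I$ is closed under extensions. We write $M_I$ for the part of the
HN filtration of $M$ with phases in $I$, and use abbreviations such as
$\cP(>t)$ and $M_{\le t}$. Up to isomorphism, $M_{>t}\to M\to M_{\le t}$
is the only triangle with middle term $M$ and outer terms in $\cP(>t)$
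and $\cP(\le t)$. The same holds for $M_{\ge t}\to M\to M_{<t}$.

For $\theta\in\R$, put
\[
 f_\theta(M)=\operatorname{Im}\bigl(e^{-i\pi\theta}Z(M)\bigr),\qquad
 g_\theta(M)=\operatorname{Re}\bigl(e^{-i\pi\theta}Z(M)\bigr).
\]
Let $0\le\eta<\frac12$ and $0\ne M\in\cP([\theta-\eta,\theta+\eta])$.
Adding the charges of the HN factors gives
\begin{equation}\label{eq:sector}
 g_\theta(M)\ge\cos(\pi\eta)\,m(M),\qquad
 Z(M)\in\R_{>0}e^{i\pi\psi}\ \text{ for some }\psi\in[\theta-\eta,\theta+\eta].
\end{equation}

Suppose that the Euler form $\chi(A,E)=\sum_n(-1)^n\dim\Hom(A,E[n])$ is
defined. Then $K_{\num}$ is the quotient of $K_0$ by the classes $v$
with $\chi(v,-)=0$, and a stability condition is \emph{numerical} if $Z$
factors through $K_{\num}$. It has the \emph{support property on
$K_{\num}$} if, in addition, this group is a lattice of finite rank and
$\|[E]\|\le C|Z(E)|$ for all semistable $E$, for some norm and some
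constant $C$.

\subsection{Matrix factorizations}\label{sec:mf}

Let $S=\C[x_1,\ldots,x_N]$, where $N\ge0$ and $\deg x_i=a_i\in\Z_{>0}$,
and let $\fm=(x_1,\ldots,x_N)$. Twists of graded modules are given by
$M(k)_j=M_{j+k}$. Fix $d\ge1$ and any $W\in S_d$, possibly zero.
A \emph{graded matrix factorization} of $W$ is a sequence
\[
 \cdots\longrightarrow E^0\xrightarrow{\ \delta^0\ }E^1
 \xrightarrow{\ \delta^1\ }E^2\longrightarrow\cdots
\]
of graded free modules of finite rank and maps of degree zero, with
$E^{i+2}=E^i(d)$, $\delta^{i+2}=\delta^i(d)$, and
$\delta^{i+1}\delta^i=W$. Chain maps and homotopies are required to have
the same periodicity. The homotopy category $\MF^{\gr}(W)$ is
triangulated, with shifts and cones defined as for
complexes~\cite[Section~3.1]{Orlov}. Up to isomorphism, its triangles
are the termwise split short exact sequences. We put $\tau E=E(1)$.

We recall the standard facts about reduced factorizations; compare~\cite{Eisenbud}.
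A factorization is \emph{reduced} if all entries of $\delta$ lie in $\fm$.
If some entry is a nonzero constant, row and column operations split
off a \emph{trivial} factorization, that is, a shift of a twist of
$S\xrightarrow{1}S\xrightarrow{W}S(d)$. Trivial factorizations are
contractible, so every object has a reduced representative.
Homotopic maps between reduced factorizations agree modulo $\fm$.
By Nakayama's lemma, a homotopy equivalence between reduced
factorizations is therefore an isomorphism. In particular, a
contractible factorization is a sum of trivial ones.

The chain endomorphisms of a factorization form a finite-dimensional
algebra. Hence an idempotent in $\MF^{\gr}(W)$ lifts to an idempotent
chain map, whose image is again a factorization. Thus $\MF^{\gr}(W)$ is
idempotent complete, and agrees with the category used in~\cite{ALT}.

For a reduced factorization with $E^0=\bigoplus_kS(p_k)$ and
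$E^1=\bigoplus_lS(q_l)$, set
\begin{equation}\label{eq:charge}
 \rk E=\operatorname{rank}E^0+\operatorname{rank}E^1,\qquad
 Z(E)=\sum_k\zeta^{p_k}-\sum_l\zeta^{q_l},\qquad \zeta=e^{2\pi i/d}.
\end{equation}
For an arbitrary object we use its reduced representative.
The function $\rk$ vanishes only on zero objects. It is subadditive in
triangles, since it equals $\dim H^0(E/\fm E)+\dim H^1(E/\fm E)$.
The formula for $Z$ gives zero on trivial factorizations, so it holds
for all representatives and defines a homomorphism $K_0\to\Z[\zeta]$.
This is the supertrace charge of~\cite{Walcher,Takahashi,KST,TodaMF}.
It satisfies $Z\circ\tau=\zeta Z$, and it is the only central charge we use.

\begin{definition}\label{def:gepner-slicing}
Let $\kappa>0$. A \emph{Gepner slicing with constant $\kappa$} on
$\MF^{\gr}(W)$ is a slicing $\cP$ such that $(Z,\cP)$ is a stability
condition of Gepner type $(\tau,2/d)$ and $|Z(E)|\ge\kappa\rk E$ for
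all semistable $E$.
\end{definition}

For such a slicing, subadditivity of the rank gives
\begin{equation}\label{eq:mass-rank}
 m(E)\ge\kappa\rk E\ge\kappa\qquad\text{for all }E\ne0.
\end{equation}

The \emph{dual} $E^\vee$ has terms $(E^\vee)^i=\Hom_S(E^{-i},S)$ and the
transposed maps. Duality is a contravariant involution of
$\MF^{\gr}(W)$ that reverses triangles and inverts both $[1]$ and $\tau$.
It preserves rank, and $Z(E^\vee)=\overline{Z(E)}$. So if $\cP$ is a
Gepner slicing with constant $\kappa$, then so is
$\cP^\vee(\phi)=\cP(-\phi)^\vee$.

\section{Lifting stability from a hyperplane}\label{sec:lifting}

In this section $N\ge1$, and $z=x_N$ has weight $a$. Put
\[
 \cD=\MF^{\gr}(W),\qquad \cC=\MF^{\gr}(W|_{z=0}),\qquad
 F:\cD\to\cC,\quad FE=E/zE,
\]
where $\cC$ is formed over $S/(z)$. The functor $F$ is exact, commutes
with $\tau$ and with duality, and preserves $Z$ and $\rk$.
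In particular, $FE=0$ implies $E=0$. Set
\[
 \eps=\max\Bigl\{0,\ \frac12-\frac ad\Bigr\},\qquad c=\cos(\pi\eps).
\]
We will use only the inequalities
\begin{equation}\label{eq:eps}
 0\le\eps<\frac12,\qquad \frac{2a}d\ge1-2\eps.
\end{equation}

\begin{theorem}\label{thm:lifting}
If $\cC$ has a Gepner slicing $\cP$ with constant $\kappa$, then $\cD$ has a
Gepner slicing $\cQ$ with constant $c\kappa$. It satisfies
$F\cQ(\phi)\subset\cP([\phi-\eps,\phi+\eps])$ for all $\phi$.
\end{theorem}

We fix $\cP$ until the end of the section; all masses are taken in $\cC$.
For an interval $I$, let $\cD_I$ consist of the objects $E$ with
$FE\in\cP(I)$. It is closed under extensions, and
$\cD_I\cap\cD_{I'}=0$ if $I$ and $I'$ are disjoint.

\begin{definition}
Let $\theta\in\R$. A \emph{$\theta$-cut} of $E\in\cD$ is a triangle
\[
 U\longrightarrow E\longrightarrow V,\qquad
 U\in\cD_{\ge\theta-\eps},\quad V\in\cD_{\le\theta+\eps}.
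\]
\end{definition}

\subsection{Two estimates}

Fix $\theta$, put $J=[\theta-\eps,\theta+\eps]$, and define two functions
on objects of $\cC$ by
\[
 p(M)=g_\theta(M_J),\qquad h(M)=f_\theta(M_{\le\theta+1}).
\]
By~\eqref{eq:sector}, we have $p(M)\ge c\,m(M_J)\ge0$. The function $p$ will
show that our sequence of modifications stabilizes, and $h$ will control
the charge of the resulting cut.

\begin{lemma}\label{lem:p}
Let $M'\to M\to M''$ be a triangle in $\cC$ with
$M'\in\cP(\ge\theta-\eps)$ and $M''\in\cP(\le\theta+\eps)$. Then
\[
 p(M)=p(M')+p(M''),\qquad m(M')\le c^{-1}m(M).
\]
\end{lemma}

\begin{proof}
The cone of $M'_{>\theta+\eps}\to M'\to M$ is an extension of $M'_J$ and
$M''$, so it lies in $\cP(\le\theta+\eps)$. The fiber of
$M\to M''\to M''_{<\theta-\eps}$ is an extension of $M'$ and $M''_J$, so it
lies in $\cP(\ge\theta-\eps)$. By uniqueness of truncations,
\[
 M'_{>\theta+\eps}\simeq M_{>\theta+\eps},\qquad
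 M''_{<\theta-\eps}\simeq M_{<\theta-\eps}.
\]
Cancelling these charges in $Z(M)=Z(M')+Z(M'')$ leaves
$Z(M_J)=Z(M'_J)+Z(M''_J)$, which gives the first assertion.
The second follows from the first isomorphism and the inequalities
$c\,m(M'_J)\le p(M')\le p(M)\le m(M_J)$.
\end{proof}

\begin{lemma}\label{lem:h}
For any triangle $M'\to M\to M''$ in $\cC$, we have
$h(M)\le h(M')+h(M'')$. For any $A\in\cP(>\theta+\eps)$, we have
$0\le h(A(a))\le h(A)$.
\end{lemma}

\begin{proof}
Let $H^i$ denote cohomology for the heart $\cP((\theta,\theta+1])$, on
which $f_\theta\ge0$. Then $h(M)=\sum_{i\ge0}(-1)^if_\theta(H^iM)$.
With $L=\ker(H^0M'\to H^0M)$, the finite exact sequence
\[
 0\to L\to H^0M'\to H^0M\to H^0M''\to H^1M'\to\cdots
\]
gives $h(M')-h(M)+h(M'')=f_\theta(L)\ge0$.

Both $h(A)$ and $h(A(a))$ are sums over the HN factors of $A$. So for the second
assertion we may take $A$ semistable of phase $\theta+x$, with $x>\eps$.
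Then $h(A)=|Z(A)|\sin\pi x$ if $x\le1$, and $h(A)=0$ otherwise.
The object $A(a)$ has the same mass and is semistable of phase
$\theta+y$, where $y=x+2a/d$. If $y>1$, then $h(A(a))=0\le h(A)$.
Otherwise $0<x<y\le1$, and $x+y>1$ by~\eqref{eq:eps}. Hence
$0\le\sin\pi y\le\sin\pi x$.
\end{proof}

\subsection{Elementary modifications}

The next two lemmas contain all the matrix computations in the inductive step.

\begin{lemma}\label{lem:modification}
Let $E\in\cD$, and let $A\to FE\to B$ be a triangle in $\cC$.
There are a morphism $u:E\to E'$ in $\cD$ and a triangle
$B\to FE'\to A(a)$ such that $Fu$ is the composition $FE\to B\to FE'$.
\end{lemma}

\begin{proof}
The inclusion $A\to\Cone(\mathrm{id}_A)$ is termwise split. Its target is a
sum of trivial factorizations, so it has the form $FT$ with $T$
contractible. After replacing $E$ by $E\oplus T$, we may therefore
assume that $A\to FE$ is a termwise split injection with cokernel $B$.
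Lift a termwise splitting to a decomposition
$E=\widetilde A\oplus\widetilde B$ into graded free modules.
Since $A$ is a subfactorization of $FE$, the component
$\widetilde A\to\widetilde B$ of $\delta$ is divisible by $z$.
Define $E'=\widetilde A(a)\oplus\widetilde B$, its differential $\delta'$,
and the map $u$ by
\[
 \delta=\begin{pmatrix}\delta_{11}&\delta_{12}\\ z\gamma&\delta_{22}\end{pmatrix},
 \qquad
 \delta'=\begin{pmatrix}\delta_{11}&z\delta_{12}\\ \gamma&\delta_{22}\end{pmatrix},
 \qquad
 u=\begin{pmatrix}z&0\\0&1\end{pmatrix}.
\]
These maps have degree zero, and $\delta'u=u\delta$. As $u$ becomes
invertible after inverting $z$, we get $\delta'\delta'=W$.
Setting $z=0$ shows that $B$ is a subfactorization of $FE'$ with quotient
$A(a)$, and that $Fu$ factors as stated.
\end{proof}

\begin{lemma}\label{lem:gap}
Given $A,B\in\cC$, the following holds for all sufficiently large $k$.
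If $E\in\cD$ and $FE\simeq A(k)\oplus B$, then there is a triangle
$E^+\to E\to E^-$ with $FE^+\simeq A(k)$ and $FE^-\simeq B$.
\end{lemma}

\begin{proof}
Take $A$, $B$, and $E$ reduced. Then $FE\simeq A(k)\oplus B$ is an
isomorphism of factorizations. Lift it to a decomposition
$E=\widetilde A(k)\oplus\widetilde B$ into graded free modules.
For $k$ large, depending only on $A$ and $B$, all entries of the
component $\widetilde A(k)\to\widetilde B$ of $\delta$ have negative
degree, so they vanish. Thus $E^+=\widetilde A(k)$ is a
subfactorization, and we put $E^-=E/E^+$.
\end{proof}

\begin{proposition}\label{prop:cuts}
For every $\theta\in\R$, every $E\in\cD$ has a $\theta$-cut $U\to E\to V$.
Moreover:
\begin{enumerate}
\item[(i)] if $E\in\cD_{\le\theta+1}$, there is one with $f_\theta(U)\ge0$;
\item[(ii)] if $E\in\cD_{\ge\theta-1}$, there is one with $f_\theta(V)\le0$.
\end{enumerate}
\end{proposition}

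\begin{proof}
Start with $E_0=E$. Given $E_n$, put
\[
 A_n=(FE_n)_{>\theta+\eps},\qquad B_n=(FE_n)_{\le\theta+\eps}.
\]
Lemma~\ref{lem:modification} gives a map $u_n:E_n\to E_{n+1}$ and a triangle
\begin{equation}\label{eq:modified}
 B_n\longrightarrow FE_{n+1}\longrightarrow A_n(a).
\end{equation}
By the Gepner property and~\eqref{eq:eps}, the object $A_n(a)[-1]$ lies in
$\cP(\ge\theta-\eps)$. The fiber of $Fu_n$ is an extension of $A_n$ and
$A_n(a)[-1]$. Hence the fiber of $u_n$ lies in $\cD_{\ge\theta-\eps}$.

\smallskip\noindent\emph{The objects $B_n$ stabilize.}
Let $K_n$ be the fiber of the composition $B_n\to FE_{n+1}\to B_{n+1}$.
It is an extension of $A_n(a)[-1]$ and $A_{n+1}$, and also an extension
of $B_{n+1}[-1]$ and $B_n$. Thus $K_n\in\cP(J)$. By Lemma~\ref{lem:p}
and~\eqref{eq:mass-rank},
\[
 p(B_n)-p(B_{n+1})=p(K_n)\ge c\kappa\rk K_n.
\]
Since $p\ge0$, there is an $n_0$ such that $K_n=0$ for all $n\ge n_0$.
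For these $n$ the map $B_n\to B_{n+1}$ is an isomorphism, so
\eqref{eq:modified} splits and $A_{n+1}\simeq A_n(a)$. Consequently
\[
 FE_{n_0+k}\simeq A_{n_0}(ka)\oplus B_{n_0}\qquad\text{for all }k\ge0.
\]

\smallskip\noindent\emph{The cut.}
By Lemma~\ref{lem:gap}, for large $n$ there is a triangle
$E^+\to E_n\to V$ with $FE^+\simeq A_n$ and $FV\simeq B_n$.
In particular, $V\in\cD_{\le\theta+\eps}$. The fiber $U$ of $E\to E_n\to V$
is an iterated extension of $E^+$ and the fibers of $u_0,\ldots,u_{n-1}$.
So $U\in\cD_{\ge\theta-\eps}$, and $U\to E\to V$ is a $\theta$-cut.

\smallskip\noindent\emph{Its charge.}
Lemma~\ref{lem:h}, applied to~\eqref{eq:modified}, gives for every $j$
\[
 h(FE_{j+1})\le h(B_j)+h(A_j(a))\le h(B_j)+h(A_j)=h(FE_j).
\]
Since $h(A_n)\ge0$, it follows that
$f_\theta(V)=h(B_n)\le h(FE_n)\le h(FE)$.
If $E\in\cD_{\le\theta+1}$, then $h(FE)=f_\theta(E)$, and
$f_\theta(U)=f_\theta(E)-f_\theta(V)\ge0$. This proves (i).

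For (ii), apply (i) to the slicing $\cP^\vee$, the phase $-\theta$, and
the object $E^\vee$. We obtain a cut $U'\to E^\vee\to V'$ with
$f_{-\theta}(U')\ge0$. Its dual $(V')^\vee\to E\to(U')^\vee$ is a
$\theta$-cut for $\cP$, and $f_\theta((U')^\vee)=-f_{-\theta}(U')\le0$.
\end{proof}

\subsection{Nested aisles}

Define full subcategories of $\cD$ by
\begin{align*}
 \cU_\theta&=\{E\in\cD_{\ge\theta-\eps}:\ f_\theta(V)\ge0
     \text{ for every $\theta$-cut }U\to E\to V\},\\
 \cV_\theta&=\{E\in\cD_{\le\theta+\eps}:\ f_\theta(U)\le0
     \text{ for every $\theta$-cut }U\to E\to V\}.
\end{align*}
The functor $\tau$ identifies $\theta$-cuts of $E$ with
$(\theta+2/d)$-cuts of $\tau E$, and $f_{\theta+2/d}\circ\tau=f_\theta$.
The same is true of $[1]$, with $1$ in place of $2/d$. Therefore
\begin{equation}\label{eq:symmetry}
 \tau\,\cU_\theta=\cU_{\theta+2/d},\quad \tau\cV_\theta=\cV_{\theta+2/d},\qquad
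 \cU_\theta[1]=\cU_{\theta+1},\quad \cV_\theta[1]=\cV_{\theta+1}.
\end{equation}

\begin{lemma}\label{lem:best-cut}
Every $E\in\cD$ has a $\theta$-cut $U\to E\to V$ with $U\in\cU_\theta$ and
$V\in\cV_\theta$.
\end{lemma}

\begin{proof}
Cuts exist by Proposition~\ref{prop:cuts}. For each of them,
Lemma~\ref{lem:p} and~\eqref{eq:mass-rank} give
$\rk U\le m(FE)/(c\kappa)$. Since $Z(U)$ is a sum of $\rk U$ numbers of
the form $\pm\zeta^j$, only finitely many charges $Z(U)$ occur.
Choose a $\theta$-cut for which $f_\theta(U)$ is maximal.

Let $U'\to V\to V'$ be a $\theta$-cut of $V$. The fiber of $E\to V'$ is
an extension of $U$ and $U'$, so it gives another $\theta$-cut of $E$.
Maximality forces $f_\theta(U')\le0$, and thus $V\in\cV_\theta$.
Now let $U''\to U\to V''$ be a $\theta$-cut of $U$. The cone of $U''\to E$
is an extension of $V''$ and $V$, so we again get a $\theta$-cut of $E$.
Hence $f_\theta(V'')=f_\theta(U)-f_\theta(U'')\ge0$, and $U\in\cU_\theta$.
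\end{proof}

Let $\Theta$ be the set of $\theta\in\R$ for which the line
$\R e^{i\pi\theta}$ contains no nonzero element of $\Z[\zeta]$.
Its complement is countable, so $\Theta$ is dense. It is invariant under
translation by $1$ and by $2/d$.

\begin{lemma}\label{lem:orthogonal}
If $\theta\in\Theta$ and $\theta\le\theta'\le\theta+\frac12-\eps$, then
$\Hom(\cU_{\theta'},\cV_\theta)=0$.
\end{lemma}

\begin{proof}
Let $u:U\to V$ be a morphism with $U\in\cU_{\theta'}$ and $V\in\cV_\theta$.
We first construct a substitute for its image. Choose a
$(\theta+\frac12)$-cut $C'\to\Cone(u)\to C''$. Then
$C'\in\cD_{\ge\theta'}$ and $C''\in\cD_{\le\theta+1}$.
Let $I$ be the fiber of $V\to\Cone(u)\to C''$. The map $u$ factors
through $I$, and there are triangles
\[
 C'[-1]\longrightarrow U\longrightarrow I,\qquad
 I\longrightarrow V\longrightarrow C''.
\]
Thus $I$ is an extension of $U$ and $C'$, and also of $C''[-1]$ and $V$.
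It follows that $I\in\cD_{\ge\theta'-\eps}\cap\cD_{\le\theta+\eps}$.

By Proposition~\ref{prop:cuts}(i), there is a $\theta$-cut
$U_1\to C''\to V_1$ with $f_\theta(U_1)\ge0$. The fiber of $V\to V_1$ is
an extension of $I$ and $U_1$, so it gives a $\theta$-cut of
$V\in\cV_\theta$. Hence
\[
 f_\theta(I)\le f_\theta(I)+f_\theta(U_1)\le0.
\]
By Proposition~\ref{prop:cuts}(ii), there is a $\theta'$-cut
$U_2\to C'[-1]\to V_2$ with $f_{\theta'}(V_2)\le0$. The cone of $U_2\to U$
is an extension of $V_2$ and $I$, so it gives a $\theta'$-cut of
$U\in\cU_{\theta'}$. Hence
\[
 f_{\theta'}(I)\ge f_{\theta'}(I)+f_{\theta'}(V_2)\ge0.
\]
Suppose that $I\ne0$. By~\eqref{eq:sector}, we have
$Z(I)\in\R_{>0}e^{i\pi\psi}$ with $\theta'-\eps\le\psi\le\theta+\eps$.
So $\psi$ is within $\eps$ of both $\theta$ and $\theta'$, and the two
inequalities say that $\theta'\le\psi\le\theta$. Then $\psi=\theta$,
which contradicts $\theta\in\Theta$. Therefore $I=0$ and $u=0$.
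\end{proof}

\begin{corollary}\label{cor:aisles}
For $\theta\le\theta'$ in $\Theta$, the following hold.
\begin{enumerate}
\item[(i)] $\cU_\theta=\{E:\Hom(E,\cV_\theta)=0\}$ and
$\cV_\theta=\{E:\Hom(\cU_\theta,E)=0\}$. In particular, both are closed
under extensions.
\item[(ii)] $\cU_{\theta'}\subset\cU_\theta$ and $\cV_\theta\subset\cV_{\theta'}$.
\item[(iii)] $\cD_{>\theta+\eps}\subset\cU_\theta$ and
$\cD_{<\theta-\eps}\subset\cV_\theta$.
\end{enumerate}
Thus $\cU_\theta$ is the aisle of a bounded t-structure.
\end{corollary}

\begin{proof}
We have $\Hom(\cU_\theta,\cV_\theta)=0$ by Lemma~\ref{lem:orthogonal}.
Given $E$, take the cut $U\to E\to V$ of Lemma~\ref{lem:best-cut}.
Since $\theta+1-\eps>\theta+\eps$, we have $\Hom(FU[1],FV)=0$.
If $E\to V$ is zero, then $V$ is a direct summand of $U[1]$, so $FV=0$
and $E\simeq U$. If $U\to E$ is zero, then $U[1]$ is a direct summand of
$V$, so $FU=0$ and $E\simeq V$. This proves (i).

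When $\theta'-\theta\le\frac12-\eps$, part (ii) follows from (i) and
Lemma~\ref{lem:orthogonal}. The general case follows by subdividing
$[\theta,\theta']$ at points of $\Theta$.

For (iii), use the same cut. If $E\in\cD_{>\theta+\eps}$, then the
extension $V$ of $E$ and $U[1]$ lies in
$\cD_{>\theta+\eps}\cap\cD_{\le\theta+\eps}=0$.
If $E\in\cD_{<\theta-\eps}$, then the extension $U$ of $V[-1]$ and $E$
lies in $\cD_{<\theta-\eps}\cap\cD_{\ge\theta-\eps}=0$.
The last assertion now follows from~\eqref{eq:symmetry} and
Lemma~\ref{lem:best-cut}.
\end{proof}

\subsection{Harder--Narasimhan filtrations}

For $\phi\in\R$, define
\[
 \cQ(\phi)=\bigcap_{\theta\in\Theta,\ \theta<\phi}\cU_\theta\ \ \cap
           \bigcap_{\theta\in\Theta,\ \theta>\phi}\cV_\theta.
\]
This is a full additive subcategory of $\cD_{[\phi-\eps,\phi+\eps]}$.

\begin{lemma}\label{lem:charge}
If $0\ne E\in\cQ(\phi)$, then $Z(E)\in\R_{>0}e^{i\pi\phi}$ and
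$|Z(E)|\ge c\kappa\rk E$. In particular, $\phi\notin\Theta$.
\end{lemma}

\begin{proof}
Let $\theta\in\Theta\cap(\phi-\frac12,\phi)$. Then $E\in\cD_{\le\theta+1}$,
so Proposition~\ref{prop:cuts}(i) gives a $\theta$-cut $U\to E\to V$ with
$f_\theta(U)\ge0$. Also $f_\theta(V)\ge0$, because $E\in\cU_\theta$.
Thus $f_\theta(E)\ge0$. In the same way, Proposition~\ref{prop:cuts}(ii)
gives $f_\theta(E)\le0$ for $\theta\in\Theta\cap(\phi,\phi+\frac12)$.
By continuity, $f_\phi(E)=0$. Finally,
$g_\phi(E)\ge c\,m(FE)\ge c\kappa\rk E$ by~\eqref{eq:sector}
and~\eqref{eq:mass-rank}.
\end{proof}

\begin{lemma}\label{lem:HN}
Let $\alpha<\beta$ lie in $\Theta$. Every nonzero
$E\in\cU_\alpha\cap\cV_\beta$ has a finite filtration with factors in
$\cQ(\phi_1),\ldots,\cQ(\phi_r)$, where $\beta>\phi_1>\cdots>\phi_r>\alpha$.
\end{lemma}

\begin{proof}
For $\theta\in\Theta\cap(\alpha,\beta)$, take the cut $U\to E\to V$ of
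Lemma~\ref{lem:best-cut}. The object $U$ is an extension of $V[-1]$ and
$E$, and $V$ is an extension of $E$ and $U[1]$. By
Corollary~\ref{cor:aisles} and~\eqref{eq:symmetry},
\[
 U\in\cU_\theta\cap\cV_\beta,\qquad V\in\cU_\alpha\cap\cV_\theta.
\]
Filtrations of $U$ and $V$, with phases in $(\theta,\beta)$ and
$(\alpha,\theta)$, combine to give the required filtration of $E$.
After finitely many subdivisions, we may thus assume that
$\beta-\alpha<1-2\eps$.

Now $\cU_\alpha\cap\cV_\beta\subset\cD_{[\alpha-\eps,\beta+\eps]}$, and this
interval has length less than $1$. By~\eqref{eq:sector}
and~\eqref{eq:mass-rank}, some positive multiple $\ell$ of the additive
function $g_{(\alpha+\beta)/2}$ is at least $1$ on all nonzero objects of
$\cU_\alpha\cap\cV_\beta$. Keeping $\ell$ fixed, we prove the assertion for
all subintervals at once, by induction on $\lfloor\ell(E)\rfloor$.

If, for some $\theta$, both $U$ and $V$ are nonzero, then
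$\ell(U),\ell(V)\le\ell(E)-1$, and the induction hypothesis applies.
Otherwise, for each $\theta\in\Theta$, the object $E$ lies in exactly one
of $\cU_\theta$ and $\cV_\theta$. By Corollary~\ref{cor:aisles}(ii), it then
belongs to $\cQ(\phi)$ for
$\phi=\sup\{\theta\in\Theta:E\in\cU_\theta\}\in[\alpha,\beta]$.
Lemma~\ref{lem:charge} excludes the endpoints.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lifting}]
By~\eqref{eq:symmetry}, we have $\cQ(\phi)[1]=\cQ(\phi+1)$ and
$\tau\cQ(\phi)=\cQ(\phi+2/d)$. If $\phi>\psi$, choose
$\theta\in\Theta\cap(\psi,\phi)$. Then $\cQ(\phi)\subset\cU_\theta$ and
$\cQ(\psi)\subset\cV_\theta$, so $\Hom(\cQ(\phi),\cQ(\psi))=0$.
By Corollary~\ref{cor:aisles}(iii), every object lies in some
$\cU_\alpha\cap\cV_\beta$, and Lemma~\ref{lem:HN} provides its HN filtration.
Thus $\cQ$ is a slicing. By Lemma~\ref{lem:charge}, it is a Gepner slicing
with constant $c\kappa$.
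\end{proof}

\section{The mass--Hom bound and numerical support}\label{sec:numerical}

It remains to compare the rank with morphism spaces, and the charge with
the Euler form. Both comparisons are standard; we include the proofs.
In the next two lemmas, $W$ has an isolated critical point at the
origin. Its partial derivatives then form a regular sequence, and
$\mu=\dim_\C S/(\partial_1W,\ldots,\partial_NW)$ is finite.

For factorizations $A$ and $E$, consider the $\Z/2$-graded complex of free
$S$-modules
\[
 \cH(A,E)=\Hom_S(A^0\oplus A^1,E^0\oplus E^1),\qquad
 D\xi=\delta_E\xi-(-1)^{|\xi|}\xi\delta_A,
\]
which contains maps of all internal degrees. The spaces $\Hom(A,E[n])$,
$n\in\Z$, are distinct homogeneous pieces of its cohomology.

\begin{lemma}\label{lem:hom-rank}
For all $A,E\in\MF^{\gr}(W)$, we have
$\sum_n\dim_\C\Hom(A,E[n])\le\mu\rk A\,\rk E$.
\end{lemma}

\begin{proof}
We reduce modulo the Jacobian ideal, as in~\cite{DM}.
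Take $A$ and $E$ reduced, and put
$\cH_i=\cH(A,E)\otimes_SS/(\partial_1W,\ldots,\partial_iW)$.
Differentiating $\delta_E\delta_E=W$ shows that
$\xi\mapsto(\partial_i\delta_E)\xi$ is an $S$-linear null-homotopy for
multiplication by $\partial_iW$. So the first map of the exact sequence
\[
 0\longrightarrow\cH_{i-1}\xrightarrow{\ \partial_iW\ }\cH_{i-1}
 \longrightarrow\cH_i\longrightarrow0
\]
is zero on cohomology, and the second is injective on cohomology.
Hence the cohomology of $\cH_0=\cH(A,E)$ has dimension at most
$\dim_\C\cH_N=\mu\rk A\,\rk E$.
\end{proof}

\begin{lemma}\label{lem:numerical}
There is an object $K$ such that
$Z(E)=\sum_{j=0}^{d-1}\zeta^j\chi(E,K(j))$ for all $E$.
\end{lemma}

\begin{proof}
We take the stabilized residue field; see~\cite{Dyckerhoff}.
Write $W=\sum_ix_iw_i$ with $w_i\in S_{d-a_i}$. Let $K$ be the exterior
algebra over $S$ on $e_1,\ldots,e_N$, with differential
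$\iota+\sum_iw_ie_i\wedge(-)$, where $\iota$ is the Koszul differential
$e_i\mapsto x_i$. It is graded so that $e_{i_1}\wedge\cdots\wedge e_{i_r}$
generates a summand $S(-a_{i_1}-\cdots-a_{i_r})$ of $K^{-r}$.

The augmentation $K\to S/\fm=\C$ induces a surjection of complexes
\[
 \cH(E,K)\longrightarrow\Hom_S(E^0\oplus E^1,\C).
\]
On its kernel, $\iota$ is exact and lowers the exterior degree by one,
while $D-\iota$ does not lower that degree. So the component of lowest
exterior degree in a cycle has the form $\iota\xi$, and subtracting $D\xi$
leaves a cycle with components only in higher degrees. The exterior degree is at
most $N$, so the kernel is acyclic.

If $E$ is reduced, the target has zero differential. Thus
$\dim\Hom(E,K(j)[n])$ is the number of summands $S(j)$ in $E^{-n}$.
In the notation of~\eqref{eq:charge}, this gives
\[
 \chi(E,K(j))=\#\{k:p_k\equiv j\bmod d\}-\#\{l:q_l\equiv j\bmod d\},
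\]
and the formula follows.
\end{proof}

We can now prove the general form of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:all-weights}
Let $W\in\C[x_1,\ldots,x_N]$ be homogeneous of degree $d\ge1$ for positive
integer weights $a_1,\ldots,a_N$. The supertrace~\eqref{eq:charge} is the
central charge of a stability condition $\sigma$ of Gepner type
$(\tau,2/d)$ on $\MF^{\gr}(W)$, and
\[
 m_\sigma(E)\ge\kappa\rk E\quad\text{for all }E,\qquad
 \kappa=\prod_{i:\ 2a_i<d}\sin\frac{\pi a_i}d.
\]
If $W$ has an isolated critical point at the origin, then $\sigma$ is
numerical, has the support property on $K_{\num}(\MF^{\gr}(W))$, and
satisfies~\eqref{eq:mass-hom} with $C_A=\mu\kappa^{-1}\rk A$ for $A\ne0$.
\end{theorem}

\begin{proof}
Suppose first that $N=0$, so that $S=\C$ and $W=0$. A reduced
factorization has zero differential. It is a direct sum of objects
$L_{i,j}$, with $i\in\{0,1\}$ and $j\in\Z$, where $L_{i,j}$ has $\C(j)$ in
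position $i$ and zero in position $1-i$. There are no nonzero morphisms between
distinct objects $L_{i,j}$. Let $\cP(\phi)$ consist of the direct sums of those
with $2j/d-i=\phi$. Since $Z(L_{i,j})=e^{\pi\sqrt{-1}\,(2j/d-i)}$, this is a Gepner
slicing with constant $1$.

Now adjoin the variables one at a time, using Theorem~\ref{thm:lifting}.
The variable $x_i$ multiplies the constant by $\sin(\pi a_i/d)$ if
$2a_i<d$, and by $1$ otherwise. With~\eqref{eq:mass-rank}, this proves
the first assertion.

Assume that the critical point is isolated. Then Lemma~\ref{lem:hom-rank}
gives~\eqref{eq:mass-hom}, and Lemma~\ref{lem:numerical} shows that $Z$
factors through $K_{\num}$. For the support property we follow
Cheng~\cite[Theorem~2.1]{Cheng}. By Riemann--Roch, there are a
finite-dimensional complex vector space $H$ with a bilinear form and a
homomorphism $\ch:K_0\to H$ such that
\[
 \chi(E,A)=\langle\ch E,\ch A\rangle.
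\]
In the setting of Theorem~\ref{thm:main}, this is the
Hirzebruch--Riemann--Roch theorem on $X$, combined with Orlov's fully
faithful functor $\MF^{\gr}(W)\to\Db(X)$. For a general weighted
homogeneous isolated singularity, it is the Riemann--Roch formula of
Polishchuk and Vaintrob~\cite[Section~4]{PV}.

Choose objects $A_1,\ldots,A_r$ whose images under $\ch$ span the same
subspace as $\ch(K_0)$. Then $v\mapsto(\chi(v,A_k))_k$ embeds $K_{\num}$
in $\Z^r$. Hence $K_{\num}$ is a lattice of finite rank, and
$\|v\|=\sum_k|\chi(v,A_k)|$ defines a norm on $K_{\num}\otimes\R$.
For semistable $E$, Lemma~\ref{lem:hom-rank} gives
\[
 \|[E]\|\le\mu\Bigl(\sum_k\rk A_k\Bigr)\rk E
 \le\mu\kappa^{-1}\Bigl(\sum_k\rk A_k\Bigr)|Z(E)|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $X$ is smooth and $d\ge2$, the origin is the only critical point of
$W$. Apply Theorem~\ref{thm:all-weights} with all weights equal to $1$,
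so that $\kappa=\sin(\pi/d)^N$ and $\mu=(d-1)^N$. Orlov's equivalence
carries the resulting stability condition to $\Ku(X)$ if $N>d$, and to
$\Db(X)$ if $N=d$.
\end{proof}

\end{document}
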